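# Rational points on nilpotent orbits via Lusztig–Spaltenstein induction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak o$ be a non-zero nilpotent orbit in the Lie algebra of an almost simple group over $\mathbb Q$. We prove that the number of its integral points of norm at most $t$ is asymptotic to $c\,t^{\dim\mathfrak o/2}(\log t)^b$, and that this main term is given by the contribution of $\mathfrak o$ to Arthur's trace formula. The numbers $b$ and $c$ are determined by the ways in which $\mathfrak o$ is induced. We deduce the Batyrev–Manin conjecture, in its thin-set form, for every projectivized nilpotent orbit of every split simple Lie algebra over a number field.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Dilation of the test function. 4. Asymptotics of the truncated integrals. 5. Equidistribution. 6. The Batyrev–Manin conjecture.

## 1. Introduction

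### 1.1. Preface

The nilpotent terms are the least accessible part of the geometric side of Arthur's trace formula. Let $G$ be a connected reductive group over $\mathbb Q$, let $\mathfrak o$ be a nilpotent orbit in its Lie algebra $\mathfrak g$, and let $f\in C_c^\infty(\mathfrak g(\mathbb A))$. The term $J_{\mathfrak o}(f)$ is a regularized value of the integral over $[G]=G(\mathbb Q)\backslash G(\mathbb A)^1$ of
$$\Theta_{\mathfrak o}(f,g)=\sum_{X\in\mathfrak o(\mathbb Q)}f(g^{-1}Xg).$$
Arthur expanded its counterpart on the group in weighted orbital integrals, with undetermined coefficients [Ar85]. Hoffmann proposed to study it through the parabolic subgroups from which $\mathfrak o$ is induced [Ho16]. For general linear groups and their inner forms, these subgroups give a direct construction of the weighted orbital integrals, due to Chaudouard [Ch17] and Lu [Lu25]. Chaudouard has now computed all the coefficients for $\mathrm{GL}(n)$ [Ch26].

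These results describe an average of $\Theta_{\mathfrak o}$. Its individual values count points: for suitable $f$, the number $\Theta_{\mathfrak o}(f,1)$ is the number of integral points of $\mathfrak o$ in a large ball. For many semisimple orbits, the work of Duke–Rudnick–Sarnak [DRS93] and Eskin–Mozes–Shah [EMS96] shows that such a count is asymptotic to its average. A nilpotent orbit raises three new difficulties. Its integral points form infinitely many arithmetic orbits, and often lie in infinitely many rational orbits. The stabilizers are not reductive. Finally, the average is usually infinite.

We prove that the count is asymptotic to the *regularized* average, for every nilpotent orbit of every almost simple group, and we compute the leading term.

### 1.2. Main results

An *induction datum* for $\mathfrak o$ is a pair $D=(P,\mathfrak o')$, where $P=M_PN_P$ is a standard parabolic $\mathbb Q$-subgroup and $\mathfrak o'$ is a nilpotent orbit in $\mathfrak m_P$ that has a rational point and induces $\mathfrak o$. Its *rank* is $r_D=\dim\mathfrak a_P^G$. The pair $(G,\mathfrak o)$ is a datum of rank $0$. Let $b(\mathfrak o)$ be the largest rank of a datum.

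An explicit recursion (2.3) attaches a number $v(D)>0$ to each datum. With $f_P$ the constant term of $f$, put
$$c_{\mathfrak o}(f)=\sum_{\substack{D=(P,\mathfrak o')\\ r_D=b(\mathfrak o)}}v(D)\int_{[M_P]}\sum_{Y\in\mathfrak o'(\mathbb Q)}f_P(m^{-1}Ym)\,dm .$$
These integrals converge absolutely. Write $f_t$ for the dilate of $f$ by $t>0$ at the real place.

**Theorem 1.1** (Corollary 4.4, Theorem 5.4). *Let $G$ be simply connected and almost simple over $\mathbb Q$. Let $\mathfrak o\neq0$ be a nilpotent orbit with a rational point, $d=\dim\mathfrak o$ and $b=b(\mathfrak o)$. For all $f\in C_c^\infty(\mathfrak g(\mathbb A))$ and $g\in G(\mathbb A)$,*
$$\lim_{t\to\infty}\frac{\Theta_{\mathfrak o}(f_t,g)}{t^{d/2}(\log t)^b}=\frac1{\operatorname{vol}[G]}\lim_{t\to\infty}\frac{J_{\mathfrak o}(f_t)}{t^{d/2}(\log t)^b}=\frac{c_{\mathfrak o}(f)}{\operatorname{vol}[G]} .$$
*For every lattice $L\subset\mathfrak g(\mathbb Q)$ and every norm on $\mathfrak g(\mathbb R)$, there is $c>0$ such that*
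$$\#\{X\in\mathfrak o\cap L:\|X\|\le t\}\sim c\,t^{d/2}(\log t)^b .$$

For instance, the regular orbit of a split group of rank $r$ has $b=r$. For split $E_8$ the count grows like $t^{120}(\log t)^8$.

Now let $\mathbf G$ be split and almost simple over a number field $E$, and define induction data over $E$. Each datum gives a finite covering
$$\mathbf G\times^P\big(\mathfrak o\cap(\mathfrak o'+\mathfrak n_P)\big)\longrightarrow\mathfrak o. \tag{1.1}$$
The datum is *birational* if this covering has degree one. Let $\beta(\mathfrak o)$ be the largest rank of a birational datum. Let $\mathbb P\mathfrak o\subset\mathbb P(\mathfrak g)$ be the image of $\mathfrak o$. Let $\mathrm H$ be the height relative to $E$ defined by an $\mathcal O_E$-lattice and arbitrary norms at the archimedean places.

**Theorem 1.2** (section 6). *Suppose $d=\dim\mathfrak o\ge4$. There are an explicit thin set $Z\subset\mathbb P\mathfrak o(E)$ and a constant $c>0$ such that*
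$$\#\{x\in\mathbb P\mathfrak o(E)\setminus Z:\mathrm H(x)\le B\}\sim c\,B^{d/2}(\log B)^{\beta(\mathfrak o)} .$$
*These are the exponents predicted by Batyrev and Manin for the closure of $\mathbb P\mathfrak o$. If one removes only a proper closed subset, or nothing, the count is asymptotic to $c'B^{d/2}(\log B)^{b(\mathfrak o)}$ with $c'>0$.*

The only non-zero orbit omitted has $\mathbb P\mathfrak o=\mathbb P^1$, where the conjecture is classical.

The thin set is needed. In $\mathfrak{sp}_{2n}$ with $n\ge3$, the orbit $[2^2,1^{2n-4}]$ has dimension $4n-2$. Its only datum of positive rank comes from the stabilizer of a line, and has degree two. So the count grows like $B^{2n-1}\log B$ on every dense open subset, and like $B^{2n-1}$ outside $Z$. Schmidt's count of quadratic points [Sc95] displays a similar phenomenon.

For minimal orbits, $\mathbb P\mathfrak o$ is a flag variety and Theorem 1.2 is due to Franke–Manin–Tschinkel [FMT89]. For matrices with separable characteristic polynomial, see [EMS96] and [Zh19], and see [JL25] for the link with orbital integrals. Repeated roots are studied in [LSZ26], and we claim no priority for the counting statement in $\mathfrak{sl}_n$. Gorodnik–Oh [GO11] prove Manin's conjecture for homogeneous spaces with large semisimple stabilizers. The stabilizers in $\mathbb P\mathfrak o$ are never reductive and are often disconnected. The recent preprint [MC26] also concerns homogeneous spaces; we have not been able to check whether it covers some of the varieties $\mathbb P\mathfrak o$.

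The proof rests on one observation: dilating $f$ moves each wall of the truncation at a speed determined by an induction datum. Several ingredients are borrowed. Truncating along the inducing parabolic subgroups comes from [Ho16] and [Ch17]. Discarding non-generic elements in a cusp comes from [Ch18] and [FL16]. The combination of non-divergence with Harder–Narasimhan filtrations follows [Sa23], and section 5 follows the method of expanding translates of [Sh96].

Since we use Ratner's theorem, we obtain no error term for the counting function. We do not compare our constant with Peyre's.

### 1.3. Plan of the article

Section 2 fixes notation and states the results we use. Section 3 estimates $\Theta_{\mathfrak o}(f_t,\cdot)$ in the cusps, uniformly in $t$. Section 4 computes its truncated integral by induction on the group. Section 5 passes from integrals to values and proves Theorem 1.1. Section 6 proves Theorem 1.2.

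## 2. Preliminaries

### 2.1. Notation

In sections 2 to 4, $G$ is any connected reductive group over $\mathbb Q$. Parabolic subgroups are defined over $\mathbb Q$, and "maximal" means maximal proper. An *orbit* is a geometric nilpotent orbit with a rational point.

We use Arthur's notation $P_0,K,\mathfrak a_P^Q,\Delta_P^Q,\hat\Delta_P^Q,\rho_P,H_P,\tau_P$ [Ar78]. A simple root $\alpha$ determines a maximal parabolic subgroup $P_\alpha$ and a fundamental weight $\varpi_\alpha$.

We give volume one to $K$, to $[N]$ for unipotent $N$, and to $\mathfrak n_P(\mathbb Q)\backslash\mathfrak n_P(\mathbb A)$. The simple coroots span lattices of covolume one in the spaces $\mathfrak a_P^Q$. The measure on $M_P(\mathbb A)^1$ is deduced from that on $G(\mathbb A)^1$ by
$$dg=e^{-2\rho_P(H)}\,dn\,dm\,dH\,dk,\qquad g=nme^Hk.$$
These choices are compatible with passage to Levi subgroups.

A *test function* is a non-negative $f\in C_c^\infty(\mathfrak g(\mathbb A))$. We put
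$$f_t(X)=f(t^{-1}X_\infty,X_{\rm fin}),\qquad f_P(Y)=\int_K\int_{\mathfrak n_P(\mathbb A)}f(k^{-1}(Y+V)k)\,dV\,dk .$$
Thus $(f_t)_P=t^{\dim\mathfrak n_P}(f_P)_t$. We always write $t=e^s$.

Fix a $K_{\rm fin}$-stable compact open subgroup $\hat L\subset\mathfrak g(\mathbb A_{\rm fin})$ and a $K_\infty$-invariant Euclidean norm on $\mathfrak g(\mathbb R)$. Each $g\in G(\mathbb A)^1$ defines a Euclidean lattice
$$L_g=\mathfrak g(\mathbb Q)\cap g_{\rm fin}\hat Lg_{\rm fin}^{-1},\qquad\|Z\|_g=\|g_\infty^{-1}Zg_\infty\|.$$
Its covolume is constant, and we normalize it to be one. Let $\lambda_1$ denote the length of a shortest non-zero vector, and put $\operatorname{ht}(g)=\log^+\lambda_1(L_g)^{-1}$.

Let $\mathfrak S^P$ be the set of $g\in G(\mathbb A)^1$ with $\alpha(H_0(g))\ge-c_0$ for all $\alpha\in\Delta_0^P$. The constant $c_0$ is chosen so that $P(\mathbb Q)\mathfrak S^P=G(\mathbb A)^1$. Put $\mathfrak S=\mathfrak S^G$.

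An element of $\mathfrak S$ can be moved by $P_0(\mathbb Q)$ to the form $g=e^Hy$, with $H=H_0(g)$ and $y$ in a fixed compact set. Then $L_g$ lies between two fixed lattices, and
$$\|Z\|_g\asymp\max_\gamma e^{-\gamma(H)}\|Z_\gamma\|, \tag{2.1}$$
where the $Z_\gamma$ are the weight components of $Z$ for the maximal split torus. In particular $1+\operatorname{ht}(g)\asymp1+\|H\|$.

### 2.2. Truncation

Define $T_R\in\mathfrak a_0^G$ by $\alpha(T_R)=R$ for all $\alpha\in\Delta_0$. Let $F^P(g,R)$ be the characteristic function of the condition
$$\varpi(H_0(\delta g)-T_R)\le0\quad\text{for all }\delta\in P(\mathbb Q),\ \varpi\in\hat\Delta_0^P.$$
For a maximal parabolic subgroup $P=\delta^{-1}P_\alpha\delta$, put $\eta_P(g,R)=\varpi_\alpha(H_0(\delta g)-T_R)$. Thus $F^G(g,R)=1$ exactly when all the $\eta_P(g,R)$ are $\le0$.

For large $R$ we have the following standard facts; see [Ar78, §6] and [FL16, §2.1].

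* **(T1)** $\sum_{Q\supset P_0}\sum_{\delta\in Q(\mathbb Q)\backslash G(\mathbb Q)}F^Q(\delta g,R)\,\tau_Q(H_Q(\delta g)-T_R)=1$.
* **(T2)** For $g\in\mathfrak S$, it suffices to test the condition defining $F^G(g,R)$ with $\delta=1$.
* **(T3)** For $g\in\mathfrak S$ and $\delta\in G(\mathbb Q)$, we have $\varpi_\alpha(H_0(\delta g))\le\varpi_\alpha(H_0(g))+O(1)$. If $\delta\notin P_\alpha$, one may subtract $c\,\alpha(H_0(g))$ from the right side, with $c>0$ fixed.

Let $\Omega_Q$ be the bounded set of $H\in\mathfrak a_Q^G$ such that $\tau_Q(H)=1$ and $\varpi(H-T_1)\le0$ for all $\varpi\in\hat\Delta_Q$.

**Lemma 2.1.** *For large $R$,*
$$F^G(g,R+1)=\sum_{Q\supset P_0}\sum_{\delta\in Q(\mathbb Q)\backslash G(\mathbb Q)}F^Q(\delta g,R)\,\mathbf 1_{\Omega_Q}(H_Q(\delta g)-T_R).$$

*Proof.* Take the pair $(Q,\delta)$ that contributes to (T1), and choose $\delta g\in\mathfrak S^Q$. The $\mathfrak a_0^Q$-component of $H_0(\delta g)-T_R$ is a non-positive combination of simple coroots. Hence $\alpha(H_0(\delta g))\ge R$ for $\alpha\notin\Delta_0^Q$, and $\delta g\in\mathfrak S$.

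The elements of $\Delta_Q^\vee$ are non-negative combinations of simple coroots. So the inequalities $\varpi(H_0(\delta g)-T_{R+1})\le0$ for $\varpi\in\hat\Delta_Q$ imply those for all $\varpi\in\hat\Delta_0$. We conclude by (T2). ∎

**Theorem 2.2** (Chaudouard [Ch18, Theorem 3.2.1 and §3.2]). *For every orbit $\mathfrak o$ and every $f$, there is a polynomial $T\mapsto J^T_{\mathfrak o}(f)$ of degree at most $\dim\mathfrak a_0^G$ such that*
$$\lim_{R\to\infty}\Big(\int_{[G]}F^G(g,R)\,\Theta_{\mathfrak o}(f,g)\,dg-J^{T_R}_{\mathfrak o}(f)\Big)=0 .$$

The term of the trace formula is $J_{\mathfrak o}(f)=J^0_{\mathfrak o}(f)$.

### 2.3. Induced orbits

Let $X\in\mathfrak p$ be nilpotent, with image $X_P$ in $\mathfrak m_P=\mathfrak p/\mathfrak n_P$. Let $\mathfrak o$ and $\mathfrak o'$ be the orbits of $X$ and $X_P$. We use two facts.

* **(I1)** ([LS79]; see also [Lu25, §2.2].) We have $\dim\mathfrak o\le\dim\mathfrak o'+2\dim\mathfrak n_P$, with equality exactly when $\mathfrak o$ is induced from $\mathfrak o'$. In that case $\mathfrak o\cap(\mathfrak o'+\mathfrak n_P)$ is a single $P$-orbit, dense in $\mathfrak o'+\mathfrak n_P$, and $G_X^\circ\subset P$.
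* **(I2)** ([Lus84, Proposition 1.2].) For $Y\in\mathfrak o'$, we have $\dim\big(\mathfrak o\cap(Y+\mathfrak n_P)\big)\le\frac12(\dim\mathfrak o-\dim\mathfrak o')$.

As in [Ch17] and [Lu25], let $\mathcal{LS}(X)$ be the set of $P$ with $X\in\mathfrak p$ for which equality holds in (I1). Let $P\subset Q$ and $X\in\mathfrak p$. Applying (I1) twice gives
$$P\in\mathcal{LS}(X)\iff Q\in\mathcal{LS}(X)\ \text{ and }\ P/N_Q\in\mathcal{LS}(X_Q). \tag{2.2}$$
So a datum $D=(P,\mathfrak o')$ and a parabolic subgroup $Q\supset P$ determine two data. One is $D_Q=(Q,\mathfrak o_Q)$, where $\mathfrak o_Q\subset\mathfrak m_Q$ is induced from $\mathfrak o'$. The other is the datum $D^Q=(P\cap M_Q,\mathfrak o')$ for $\mathfrak o_Q$.

Complete $X\in\mathfrak g(\mathbb Q)$ to a rational $\mathfrak{sl}_2$-triple $(X,h,X^-)$, with $h=0$ if $X=0$. Let $U_X$ be the unipotent radical of $G_X$. Its Lie algebra is the part of $\mathfrak g_X$ of positive $h$-weight, and it permutes the choices of triple transitively. The group $G_X$ is the semidirect product of $U_X$ and the centralizer $C_X$ of the triple. Put
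$$a_X(\sigma)=\exp(-\sigma h/2)\in G(\mathbb R).$$

**Lemma 2.3.** *Let $P\in\mathcal{LS}(X)$ be maximal. Then $h\in\mathfrak p$, and there is $\kappa(X,P)>0$ such that*
$$\eta_P(u\,a_X(\sigma)g,R)=\eta_P(g,R)-\sigma\kappa(X,P)\qquad(u\in U_X(\mathbb A)).$$
*The number $\kappa(X,P)$ depends only on the datum $D$ conjugate to $(P,\mathfrak o')$. We also write it $\kappa(D)$.*

*Proof.* The $P$-orbit of $X$ is a cone by (I1), so $[Z,X]=2X$ for some $Z\in\mathfrak p$. Then $h-Z\in\mathfrak g_X\subset\mathfrak p$.

The fundamental weight $\varpi_P$ is a positive multiple of the trace on $\mathfrak n_P$. Since $U_X\subset P$, the formula holds with $\kappa=\frac12\varpi_P(h)$. This depends only on $D$, again by (I1).

The line $\bigwedge^{\rm top}\mathfrak n_P$ is killed by $X$, so its $h$-weight is non-negative. If the weight were zero, the triple would lie in $\mathfrak p$, hence in a Levi subalgebra of $\mathfrak p$. Then $X$ would centralize a non-zero vector of the opposite nilradical, which contradicts $\mathfrak g_X\subset\mathfrak p$. ∎

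Put $v(D)=1$ if $r_D=0$. For $D=(P,\mathfrak o')$ of positive rank, define
$$v(D)=\frac1{r_D}\sum_{\substack{Q\supset P\\ Q\text{ maximal}}}\kappa(D_Q)\,v(D^Q). \tag{2.3}$$

### 2.4. Auxiliary results

**Lemma 2.4.** *Let $S_1,\dots,S_N\subset\mathbb C$ have cardinalities $n_1\ge\dots\ge n_N\ge1$. A subvariety of $\mathbb C^N$ of dimension at most $j\le N$ and degree $e$ contains at most $e\,n_1\cdots n_j$ points of $\prod S_i$.*

*Proof.* Treat each irreducible component by induction on $N$. If the last coordinate is constant on it, discard that coordinate. Otherwise cut the component into $n_N$ slices of smaller dimension, and use Bézout's theorem and $n_N\le n_j$. ∎

**Theorem 2.5** (Kleinbock–Margulis). *Let $L$ be a lattice in $\mathbb R^n$ and $(u_z)$ a unipotent one-parameter group. Suppose that every non-zero sublattice whose span is stable under $(u_z)$ has covolume at least $1$. Then the set of $z\ge0$ with $\lambda_1(u_zL)<\varepsilon$ has upper density at most $C\varepsilon^\theta$, where $C,\theta>0$ depend only on $n$.*

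This is [KM98, Theorem 5.2], applied on long intervals. Its hypothesis holds there because only finitely many sublattices have covolume less than $1$, and the covolume of a non-stable sublattice is unbounded in $z$.

By Fatou's lemma, a bound on upper densities that holds along almost every orbit of a flow gives the same bound for the relative measure of the set, for any finite invariant measure. We use this without further comment.

## 3. Dilation of the test function

The aim of this section is Proposition 3.4, which describes $\Theta_{\mathfrak o}(f_t,\cdot)$ in a cusp uniformly in $t$.

Fix an orbit $\mathfrak o$ of dimension $d$, a test function $f$, and a $G(\mathbb Q)$-stable subset $\Xi\subset\mathfrak o(\mathbb Q)$. We call $\Xi$ *complete* if it equals $\mathfrak o(\mathbb Q)$. The other subsets are needed only for Theorem 1.2.

A *pair* is an element $(X,g)$ of $G(\mathbb Q)\backslash(\Xi\times G(\mathbb A)^1)$. For $s\ge0$, define a measure on pairs by
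$$\mu_s(\Phi)=t^{-d/2}\int_{[G]}\sum_{X\in\Xi}\Phi(X,g)\,f_t(g^{-1}Xg)\,dg,$$
and put $m(s,R)=\mu_s(F^G(\cdot,R))$.

For a datum $D=(Q,\mathfrak o')$, let $\Xi_D\subset\mathfrak o'(\mathbb Q)$ be the projection of $\Xi\cap(\mathfrak o'+\mathfrak n_Q)$. It is complete if $\Xi$ is. Let $m_D(s,R)$ be the analogue of $m(s,R)$ for $(M_Q,\Xi_D,f_Q)$.

**Convention.** In estimates, $R$ is large and $0\le s\le R^A$, where $A$ is arbitrary but fixed. Implied constants and the number $\epsilon>0$ may depend on $G$, $f$ and $A$, and may change from line to line.

### 3.1. The dilation formula

**Lemma 3.1.** *For measurable $\Phi\ge0$ and $\sigma\ge0$, we have $\mu_{s+\sigma}(\Phi)=\mu_s(\Phi_\sigma)$, where*
$$\Phi_\sigma(X,g)=\int_{[U_X]}\Phi(X,u\,a_X(\sigma)g)\,du .$$

*Proof.* The function $\Phi_\sigma$ does not depend on the choice of triple. Unfold the contribution of the rational orbit of $X$, and integrate first over $[U_X]$. What remains is an integral over $C_X(\mathbb Q)U_X(\mathbb A)\backslash G(\mathbb A)^1$.

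The element $a=a_X(\sigma)$ centralizes $C_X$ and normalizes $U_X$, and $a^{-1}Xa=e^\sigma X$. The substitution $g\mapsto ag$ therefore turns $f_{e^\sigma t}$ into $f_t$. Its Jacobian is $\exp\big(\frac\sigma2\operatorname{tr}(\operatorname{ad}h\,|\operatorname{Lie}U_X)\big)$.

This trace is the sum of the highest weights of the irreducible $\mathfrak{sl}_2$-summands of $\mathfrak g$. So it equals $\dim\mathfrak g-\dim\mathfrak g_X=d$. ∎

### 3.2. A first bound

Let $\mathfrak g^i$ be the sum of the eigenspaces of $\operatorname{ad}h$ with eigenvalue at least $i$. This filtration depends only on $X$. It is obtained from the kernels and images of the powers of $\operatorname{ad}X$ by a bounded number of sums and intersections. Give the graded pieces of $L_g$ their quotient norms, and put
$$\ell(X,g)=\max_i\log^+\lambda_1(\operatorname{gr}^iL_g)^{-1}.$$
Then $\operatorname{ht}(g)\le\ell(X,g)$. Left translation of $g$ by $U_X(\mathbb A)$ preserves $\ell$. Left translation by $a_X(\sigma)$ changes it by $O(\sigma)$.

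**Lemma 3.2.** *If $f_t(g^{-1}Xg)\ne0$, then $\ell(X,g)\ll1+s+\operatorname{ht}(g)$. Moreover, for some $C$ and all $S\ge 0$,*
$$\mu_s\{\ell\le S\}\ll(1+s+S)^C .$$
*In particular $m(s,R)\ll R^{C'}$ for some $C'$.*

*Proof.* Put $N=2te^{\operatorname{ht}(g)}$. In a reduced basis of $L_g$, the norm differs from the standard one by a factor $O(N^{O(1)})$. A fixed multiple of $\operatorname{ad}X$ is an integer matrix with entries $O(N^{O(1)})$. By Cramer's rule, each $L_g\cap\mathfrak g^i$ has covolume $O(N^{O(1)})$.

The norm of the image of $Z$ in $\operatorname{gr}^iL_g$ is the covolume of $\mathbb ZZ+(L_g\cap\mathfrak g^{i+1})$ divided by that of $L_g\cap\mathfrak g^{i+1}$. Every sublattice has covolume $\gg N^{-O(1)}$. This proves the first assertion.

By Lemma 3.1,
$$\mu_s\{\ell\le S\}\le\mu_0\{\ell\le S+O(s)\}\le\mu_0\{\operatorname{ht}\le S+O(s)\}.$$
The right side has polynomial growth by Theorem 2.2. Finally, $F^G(g,R)=1$ implies $\operatorname{ht}(g)\ll R$. ∎

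### 3.3. Regular pairs

When $t$ is much larger than $e^R$, the support of $f_t$ does not force $X$ into the parabolic subalgebra of a cusp of height $R$. We show that $X$ nevertheless lies there for most pairs.

Call $(X,g)$ *$R$-regular* if $\operatorname{ad}X$ maps each vector of $L_g$ of length at most $e^{R/4}$ into the span of the vectors of $L_g$ of length at most $e^{R/2}$.

**Lemma 3.3.** *Fix $C_1>0$. The pairs with $\operatorname{ht}(g)\le C_1R$ that are not $R$-regular have $\mu_s$-measure $O(e^{-\epsilon R})$.*

*Proof.* The flow $(X,g)\mapsto(X,\exp(zX)g)$, $z\in\mathbb R$, preserves $\mu_s$ and $\ell$. By Lemma 3.2, the pairs in question lie, up to a null set, in an invariant set $\{\ell\le S\}$ of measure $O(R^{O(1)})$. It suffices to show that, along each orbit, the non-regular times have upper density $O(e^{-\epsilon R})$.

Among the non-zero primitive sublattices of $L_g$ whose span is stable under $\operatorname{ad}X$, choose $L_1$ minimizing $\operatorname{covol}^{1/\operatorname{rank}}$. Repeat this in the quotient. We obtain a stable filtration $0=L_0\subset L_1\subset\cdots$, and the numbers
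$$\rho_i=\operatorname{covol}(L_i/L_{i-1})^{1/\operatorname{rank}(L_i/L_{i-1})}$$
are non-decreasing.

Theorem 2.5 applies to each $L_i/L_{i-1}$ rescaled by $\rho_i^{-1}$. So, outside a set of times of upper density $O(\varepsilon^\theta)$, we have $\lambda_1(L_i/L_{i-1})\ge\varepsilon\rho_i$ for all $i$.

Consider such a time, and let $n=\dim\mathfrak g$. By Minkowski's second theorem, $L_i/L_{i-1}$ is spanned by vectors of length $O(\varepsilon^{-n}\rho_i)$. By induction on $i$, so is $L_i$.

Let $Z\neq0$ have length at most $e^{R/4}$, and let $i$ be minimal with $Z\in L_i$. Then $\varepsilon\rho_i\le e^{R/4}$. The vector $[X,Z]$ lies in the span of $L_i$, which is spanned by vectors of length $O(\varepsilon^{-n-1}e^{R/4})$. Take $\varepsilon^{-n-1}=e^{R/8}$. ∎

### 3.4. Calculation in a cusp

Let $Q\ne G$ be standard and $r\in\mathbb R$ fixed. Let $\Omega$ be a measurable subset of a fixed bounded part of $\mathfrak a_Q^G$. Put
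$$\mathcal C(Q,\Omega,r)=\{g\in Q(\mathbb Q)\backslash G(\mathbb A)^1:F^Q(g,R+r)=1,\ H_Q(g)-T_R\in\Omega\},$$
where $T_R$ is projected to $\mathfrak a_Q^G$. By the *mass* of a set of $X\in\Xi$ over $\mathcal C=\mathcal C(Q,\Omega,r)$ we mean $t^{-d/2}\int_{\mathcal C}\sum_Xf_t(g^{-1}Xg)\,dg$.

**Proposition 3.4.**

1. *The elements $X$ with $Q\notin\mathcal{LS}(X)$ have mass $O(e^{-\epsilon R})$.*
2. *For a datum $D=(Q,\mathfrak o')$, the elements of $\mathfrak o'+\mathfrak n_Q$ have mass at most*
$$\operatorname{vol}(\Omega)\,m_D(s,R+r)+O(e^{-\epsilon R}).$$
*If $\Xi$ is complete, their mass equals this expression.*

*Proof.* Represent $g\in\mathcal C$ by an element of $\mathfrak S^Q$, and put $H=H_0(g)$. As in Lemma 2.1, we have $\alpha(H)\ge R-O(1)$ for $\alpha\notin\Delta_0^Q$. Hence $g\in\mathfrak S$ and $\|H\|\ll R$, and
$$\gamma(H)\ge R-O(1)\quad\text{for every root }\gamma\text{ in }\mathfrak n_Q. \tag{3.1}$$
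By (T3), $\mathcal C$ injects into $[G]$. We may assume that $g=e^Hy$ as in (2.1).

*Elements outside $\mathfrak q$.* By (2.1) and (3.1), the vectors of $L_g$ of length at most $e^{R/2}$ lie in $\mathfrak q$. The space $\mathfrak m_0$ is spanned by vectors of bounded length. If $(X,g)$ is $R$-regular, then $[X,\mathfrak m_0]\subset\mathfrak q$, and so $X\in\mathfrak q$. Lemma 3.3 therefore bounds the mass of the elements outside $\mathfrak q$.

*Elements of $\mathfrak q$.* Write $X=Y+V$, with $V\in\mathfrak n_Q(\mathbb Q)$ and $Y$ in an orbit $\mathfrak o'\subset\mathfrak m_Q$ of dimension $d'$. Put $N=\dim\mathfrak n_Q$, and let $m$ be the $M_Q(\mathbb A)^1$-component of $g$.

If $f_t(g^{-1}Xg)\ne0$, then $f'_t(m^{-1}Ym)\ge1$ for a fixed test function $f'$ on $\mathfrak m_Q(\mathbb A)$. By Lemma 3.2 for $M_Q$, the number of such $Y$, integrated over $F^{M_Q}(m,R+r)=1$, is
$$O(t^{d'/2}R^{O(1)}). \tag{3.2}$$
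For each $Y$, the element $V$ lies in a fixed lattice and in a box with sides $O(te^{\gamma(H)})$. The product of the numbers $e^{\gamma(H)}$ is $e^{2\rho_Q(H)}$, which cancels the factor $e^{-2\rho_Q(H)}$ in $dg$.

Suppose that $\mathfrak o'$ does not induce $\mathfrak o$. By (I1) and (I2), $V$ lies on a variety of bounded degree and of dimension at most $(d-d')/2\le N-1$. By Lemma 2.4 and (3.1), the number of such $V$ is
$$O\big(t^{(d-d')/2}e^{2\rho_Q(H)}e^{-R}\big).$$
Together with (3.2), this proves assertion 1.

Suppose now that $\mathfrak o'$ induces $\mathfrak o$, so that $d=d'+2N$. Only $Y\in\Xi_D$ contribute. We bound their contribution by summing over all $V\in\mathfrak n_Q(\mathbb Q)$. By (3.1), this is a Riemann sum of mesh $O(e^{-R})$, so
$$\sum_{V\in\mathfrak n_Q(\mathbb Q)}f_t(g^{-1}(Y+V)g)=\int_{\mathfrak n_Q(\mathbb A)}f_t(g^{-1}(Y+V)g)\,dV+O\big(t^Ne^{2\rho_Q(H)}e^{-R}\big).$$
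If $\Xi$ is complete, the terms we have added lie on a hypersurface of bounded degree. By Lemma 2.4 they are absorbed by the same error.

After integration over $K$, the integral on the right becomes $t^Ne^{2\rho_Q(H)}(f_Q)_t(m^{-1}Ym)$. Summing over $Y$ and integrating over the remaining variables gives the main term of assertion 2. The error is controlled by (3.2). ∎

## 4. Asymptotics of the truncated integrals

In this section we compute the increments of $m(s,R)$ in each variable, and deduce its leading term.

### 4.1. Variation of the truncation parameter

Let $F_X(g,R)$ be the characteristic function of the condition that $\eta_P(g,R)\le0$ for all maximal $P\in\mathcal{LS}(X)$. Clearly $F^G\le F_X$.

**Proposition 4.1.** *We have*
$$m(s,R+1)-m(s,R)\le\sum_{\substack{D=(Q,\mathfrak o')\\ r_D\ge1}}\operatorname{vol}(\Omega_Q)\,m_D(s,R)+O(e^{-\epsilon R}), \tag{4.1}$$
*with equality if $\Xi$ is complete. Moreover,*
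$$\mu_s\big(F_X(\cdot,R)-F^G(\cdot,R)\big)=O(e^{-\epsilon R}). \tag{4.2}$$

*Proof.* Lemma 2.1 and Proposition 3.4 give (4.1).

By Lemma 2.1, the set $\{F^G(g,R)=0\}$ is the union of the sets $\mathcal C(Q,\Omega_Q,0)$ formed with the parameters $R+j$, for $j\ge0$ and $Q\neq G$. Suppose that $g$ lies in one of them and that $Q\in\mathcal{LS}(X)$. Any maximal $P\supset Q$ then belongs to $\mathcal{LS}(X)$ by (2.2), and $\eta_P(g,R)>0$. Hence $F_X(g,R)=0$.

By Proposition 3.4(1), the remaining pairs have measure $\ll\sum_je^{-\epsilon(R+j)}$. ∎

### 4.2. Variation of the dilation

**Proposition 4.2.** *There is $r>0$ such that, for $0\le\sigma\le1$,*
$$-O(e^{-\epsilon R})\le m(s+\sigma,R)-m(s,R)\le\sigma\sum_{r_D=1}\kappa(D)\,m_D(s,R+r)+O(e^{-\epsilon R}).$$
*If $\Xi$ is complete, the difference is also at least*
$$\sigma\sum_{r_D=1}\kappa(D)\,m_D(s,R-r)-O(e^{-\epsilon R}).$$

*Proof.* By (4.2) we may replace $F^G$ by $F_X$. By Lemmas 3.1 and 2.3, the difference then becomes $\mu_s(\mathcal A)$. Here $\mathcal A$ is the set of pairs such that $\eta_P(g,R)\le\sigma\kappa(X,P)$ for all maximal $P\in\mathcal{LS}(X)$, and $\eta_P(g,R)>0$ for at least one of them. This gives the first inequality.

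We need one remark. Let $P=P_\alpha$, and suppose that $\eta_P(g,R)$ is bounded. For $\gamma\in\Delta_0^P$, let $\varpi_\gamma^P\in\hat\Delta_0^P$ be the corresponding weight. Since $\varpi_\gamma-\varpi_\gamma^P$ is a multiple of $\varpi_\alpha$,
$$\varpi_\gamma(H_0(\delta g)-T_R)=\varpi^P_\gamma(H_0(\delta g)-T_R)+O(1)\qquad(\delta\in P(\mathbb Q)). \tag{4.3}$$
For a datum $D=(P,\mathfrak o')$ of rank one, let $\Omega_D\subset\mathfrak a_P^G$ be the interval $0<\varpi_\alpha\le\sigma\kappa(D)$. Its measure is $\sigma\kappa(D)$.

*Upper bound.* On $\mathcal A$ we have $F_X(g,R+r_1)=1$ for a fixed $r_1$. By (4.2), we may assume that $F^G(g,R+r_1)=1$. Conjugate the pair so that some $P\in\mathcal{LS}(X)$ with $\eta_P(g,R)>0$ is standard, and let $D$ be its datum.

By (4.3), we have $F^P(g,R+r)=1$ if $r$ is large enough. So $g\in\mathcal C(P,\Omega_D,r)$, and Proposition 3.4(2) applies.

*Lower bound.* Let $g\in\mathcal C(P,\Omega_D,-r)$ be represented in $\mathfrak S^P$, hence in $\mathfrak S$. If $r$ is large enough, then (4.3) and (T3) show that $\eta_{P'}(g,R)<0$ for every maximal $P'$ not conjugate to $P$. Since $\alpha(H_0(g))\ge R-O(1)$, (T3) gives the same inequality for the conjugates $P'\ne P$ of $P$.

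Thus $P$ is the only maximal parabolic subgroup with $\eta_P(g,R)>0$. The pairs with $g\in\mathcal C(P,\Omega_D,-r)$ and $X\in\mathfrak o'+\mathfrak n_P$ therefore form disjoint subsets of $\mathcal A$ as $D$ varies. Apply Proposition 3.4(2) again. ∎

### 4.3. The leading term

For $D=(P,\mathfrak o')$, put
$$I_D(\Xi,f)=\int_{[M_P]}\sum_{Y\in\Xi_D}f_P(m^{-1}Ym)\,dm\in[0,\infty].$$
Call an integer $b\ge0$ *admissible* for $(\Xi,f)$ if $I_D(\Xi,f)=0$ whenever $r_D>b$. The integer $b(\mathfrak o)$ is always admissible. Put
$$c_b(\Xi,f)=\sum_{r_D=b}v(D)\,I_D(\Xi,f).$$

By (2.2) and the transitivity of constant terms, $I_{D^Q}(\Xi_{D_Q},f_Q)=I_D(\Xi,f)$. So if $b\ge1$ is admissible and $D=(Q,\mathfrak o')$ has positive rank, then $b-1$ is admissible for $(\Xi_D,f_Q)$. The definition (2.3) gives
$$b\,c_b(\Xi,f)=\sum_{\substack{D=(Q,\mathfrak o')\\ r_D=1}}\kappa(D)\,c_{b-1}(\Xi_D,f_Q). \tag{4.4}$$

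**Theorem 4.3.** *Let $b$ be admissible. Then $c_b=c_b(\Xi,f)$ is finite, and*
$$m(s,R)\le c_b\,s^b+O\big(bR(s+R)^{b-1}+e^{-\epsilon R}\big),$$
*with equality if $\Xi$ is complete. For $0\le\sigma\le1$,*
$$|m(s+\sigma,R)-m(s,R)|\ll b(s+R)^{b-1}+e^{-\epsilon R}. \tag{4.5}$$

*Proof.* We argue by induction on $b$, for all groups at once. By Lemma 3.1, the total mass $\mu_s(1)$ does not depend on $s$. The same holds on the Levi subgroups, so $m_D(s,R)\le I_D(\Xi,f)$.

If $b=0$, it follows that $m_D=0$ for all data of positive rank. Summing (4.1) over $R,R+1,\dots$ shows that $\mu_s(1)=m(s,R)+O(e^{-\epsilon R})$. Since $\mu_s(1)=\mu_0(1)=c_0$, all the assertions follow.

Let $b\ge1$. Then $c_b$ is finite by (4.4). The induction hypothesis gives $m_D(s,R)\ll(s+R)^{b-1}$ when $r_D\ge1$. Hence (4.1) gives $m(0,R)\ll R^b$, and Proposition 4.2 gives (4.5).

Inserting the induction hypothesis and (4.4) into Proposition 4.2, we get
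$$m(j+1,R)-m(j,R)\le b\,c_b\,j^{b-1}+O\big((b-1)R(j+R)^{b-2}+e^{-\epsilon R}\big),$$
with equality in the complete case. Sum over the integers $0\le j\le s-1$, and use (4.5) for the last partial step. ∎

### 4.4. Comparison with the trace formula

**Corollary 4.4.** *For every connected reductive $G$ and every orbit $\mathfrak o$,*
$$\lim_{t\to\infty}t^{-d/2}(\log t)^{-b(\mathfrak o)}J_{\mathfrak o}(f_t)=c_{\mathfrak o}(f).$$

*Proof.* Take $\Xi$ complete, and put $j(s,R)=t^{-d/2}J^{T_R}_{\mathfrak o}(f_t)$. This is a polynomial in $R$. For fixed $s$, Theorem 2.2 says that $m(s,R)-j(s,R)\to0$.

Letting $R\to\infty$ in (4.1), we see that $j$ and its analogues $j_D$ satisfy (4.1) exactly, with no error term. By induction on the semisimple rank, the increment of $m-j$ from $R$ to $R+1$ is $O(e^{-\epsilon R})$. Summing these increments gives
$$m(s,R)-j(s,R)=O(e^{-\epsilon R}),$$
uniformly for $s\le R^A$.

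Let $n=1+\dim\mathfrak a_0^G$. Since $j(s,\cdot)$ has degree less than $n$,
$$j(s,0)=\sum_{i=1}^n(-1)^{i-1}\binom ni\,j(s,i\sqrt s).$$
The coefficients have sum $1$, so Theorem 4.3 gives the result. ∎

## 5. Equidistribution

From now on $G$ is simply connected and almost simple over $\mathbb Q$, and $\mathfrak o\ne0$. Then $G(\mathbb R)$ is connected, and no element of $\mathfrak o(\mathbb R)$ lies in a proper ideal of $\mathfrak g(\mathbb R)$.

Let $K'\subset K_{\rm fin}$ be an open subgroup and $\Gamma=G(\mathbb Q)\cap K'$. By strong approximation, $[G]/K'=\Gamma\backslash G(\mathbb R)$. We write $\langle\phi\rangle$ for the mean of a function on this space.

### 5.1. Translates of compact unipotent orbits

Fix a real triple $(X_0,h,X_0^-)$ with $X_0\in\mathfrak o(\mathbb R)$. Put $U=U_{X_0}(\mathbb R)$ and $a_\sigma=\exp(-\sigma h/2)$.

**Lemma 5.1.** *Let $V$ be a finite-dimensional representation of $G(\mathbb R)$ without non-zero invariant vectors. Then the eigenvalues of $h$ on $V^U$ are at least $1$.*

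*Proof.* They are non-negative integers, because $X_0$ kills $V^U$. A vector of weight zero in $V^U$ is killed by the triple and by $\operatorname{Lie}U$. It is therefore killed by the sum $\mathfrak g'$ of the non-trivial $\mathfrak{sl}_2$-summands of $\mathfrak g$.

The subalgebra generated by $\mathfrak g'$ is normalized by $\mathfrak g'$ and by the centralizer of the triple. So it is an ideal. It contains $X_0$, hence it is $\mathfrak g$. ∎

**Proposition 5.2.** *Let $\nu_i$ be the invariant probability measures on compact orbits $x_iU\subset\Gamma\backslash G(\mathbb R)$. If $\sigma_i/(1+\operatorname{ht}(x_i))\to\infty$, then the translates $\nu_ia_{\sigma_i}$ converge to the invariant probability measure.*

*Proof.* Call a rational subspace $0\ne W\subsetneq\mathfrak g$ *stable at* $x=\Gamma g$ if it is stable under $gUg^{-1}$. This property is unchanged when $g$ is multiplied on the right by $U$ or by $a_\sigma$.

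Let $w$ generate the top exterior power of $W\cap L_g$. Let $w_+$ be its projection onto the $G$-stable complement of the invariants in $\bigwedge\mathfrak g$. Since $W$ is not an ideal, $w_+\neq0$. It is rational with bounded denominator, so $\|g^{-1}w_+\|\gg e^{-C\operatorname{ht}(x)}$. The vector $g^{-1}w_+$ is fixed by $U$, and Lemma 5.1 has two consequences.

* (a) For $\sigma\ge0$ and $u\in U$, the covolume of $W$ at $xua_\sigma$ is $\gg e^{\sigma/2-C\operatorname{ht}(x)}$.
* (b) As $\sigma\to-\infty$, we have $\|a_\sigma^{-1}g^{-1}w_+\|\to0$. Hence $\operatorname{ht}(xa_\sigma)\to\infty$.

Fix $r\in\mathbb R$, and consider the $U$-invariant measure $\nu_ia_{\sigma_i+r}$. For large $i$, (a) shows that all stable subspaces at points of its support have covolume at least $1$.

At a given point, almost every one-parameter subgroup of $U$ stabilizes no other rational subspace, as there are only countably many to avoid. By Fubini's theorem, one such subgroup works at almost every point. Theorem 2.5 gives
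$$(\nu_ia_{\sigma_i+r})\{\lambda_1<\varepsilon\}\le C\varepsilon^\theta ,$$
with $C$ independent of $i$ and $r$.

So every weak limit $\nu$ of the measures $\nu_ia_{\sigma_i}$ is a $U$-invariant probability measure, and $(\nu a_r)\{\lambda_1<\varepsilon\}\le C\varepsilon^\theta$ for all $r$. Letting $r\to-\infty$ and using (b), we find that $\nu$-almost no point has a stable subspace.

By Ratner's theorem [Ra91], each ergodic component of $\nu$ is the invariant probability measure on a closed orbit $\Gamma gH$, where $H\supset U$ is a closed connected subgroup. Let $\mathbf H$ be the Zariski closure of $\Gamma\cap gHg^{-1}$. It is defined over $\mathbb Q$. By Borel's density theorem [Da80], it contains every unipotent one-parameter subgroup of $gHg^{-1}$.

If $\mathbf H\neq G$, then its Lie algebra is a stable subspace at every point of the orbit. So $\mathbf H=G$ for almost every component. Then $\operatorname{Lie}H$ is an ideal containing $X_0$, and $H=G(\mathbb R)$. ∎

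### 5.2. From integrals to values

For admissible $b$, the expression $c_b(\Xi,\cdot)$ is given by a positive measure on $\mathfrak g(\mathbb A)$. This measure is $G(\mathbb A)$-invariant, because it is parabolically induced from invariant measures. By (I1), it is carried by the elements whose real component lies in $\mathfrak o(\mathbb R)$.

**Proposition 5.3.** *Let $b$ be admissible for $(\Xi,f)$, and let $\phi\in C_c([G]/K')$. Then*
$$\mu_s(\phi)=\langle\phi\rangle\,m(s,s^{1/3})+o(s^b)\qquad(s\to\infty).$$

*Proof.* We may assume $0\le\phi\le1$. Put $R=s^{1/3}$ and $\sigma=s^{1/2}$.

Let $\chi:\mathfrak g(\mathbb R)\to[0,1]$ be smooth and zero near $\overline{\mathfrak o}(\mathbb R)\setminus\mathfrak o(\mathbb R)$. By dominated convergence, we can make $c_b(\Xi,(1-\chi)f)$ arbitrarily small. By Theorem 4.3, it suffices to treat $\chi f$. So we assume that the projection of the support of $f$ to $\mathfrak g(\mathbb R)$ meets $\mathfrak o(\mathbb R)$ in a compact set.

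By Lemma 3.1, $\mu_s(\phi)=\mu_{s-\sigma}(\phi_\sigma)$. Consider a pair in the support of $\mu_{s-\sigma}$ with $F^G(g,R)=1$. Modulo $K'$ we may take $g\in G(\mathbb R)$. Then
$$g^{-1}Xg=e^{s-\sigma}y^{-1}X_0y,$$
where $X_0$ is one of finitely many representatives of the real orbits and $y$ lies in a fixed compact set.

Put $g'=gy^{-1}$. Conjugation by $g'^{-1}$ carries $U_X(\mathbb R)$ to $U$, and carries the neutral element of $X$ to a $U$-conjugate of $h$. Hence
$$U_X(\mathbb R)\,a_X(\sigma)g=g'Ua_\sigma y.$$
By strong approximation for $U_X$, the number $\phi_\sigma(X,g)$ is the mean of $\phi(\,\cdot\,a_\sigma y)$ over the compact orbit $\Gamma g'U$. Since $\operatorname{ht}(g')\ll R=o(\sigma)$, Proposition 5.2 shows that $\phi_\sigma(X,g)\to\langle\phi\rangle$ uniformly on these pairs.

Using (4.5) and $m(s,R)\ll s^b$, we obtain
$$\mu_s(\phi)\ge(\langle\phi\rangle-o(1))\,m(s-\sigma,R)=\langle\phi\rangle\,m(s,R)-o(s^b).$$
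For the opposite inequality, choose $\psi\in C_c([G]/K')$ with $\phi\le\psi\le1$ and $\langle\psi\rangle$ close to $1$. Apply the lower bound to $\psi-\phi$, and use $\mu_s(\psi)\le m(s,R)$. ∎

Fix a locally constant, compactly supported $f_{\rm fin}\ge0$. Suppose that $b$ is admissible for $(\Xi,f_\infty\otimes f_{\rm fin})$ for every $f_\infty$. Then
$$\lambda(f_\infty)=c_b(\Xi,f_\infty\otimes f_{\rm fin})$$
defines a Radon measure on $\mathfrak g(\mathbb R)$. It is a non-negative combination of the invariant measures on the real orbits in $\mathfrak o(\mathbb R)$.

**Theorem 5.4.** *Let $f_\infty\geq 0$ be bounded, compactly supported and continuous $\lambda$-almost everywhere. Put $f=f_\infty\otimes f_{\rm fin}$. For every $g\in G(\mathbb A)$,*
$$\limsup_{t\to\infty}\ t^{-d/2}(\log t)^{-b}\sum_{X\in\Xi}f_t(g^{-1}Xg)\le\frac{\lambda(f_\infty)}{\operatorname{vol}[G]} .$$
*If $\Xi$ is complete, the limit exists and equality holds.*

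*Proof.* Choose $K'$ so that $f_{\rm fin}$ is invariant under conjugation by $K'$. Given $\delta>0$, there are smooth compactly supported functions $0\le f^-\le f^+$ and a neighbourhood $\mathcal U$ of $1$ in $G(\mathbb R)$ such that $\lambda(f^+-f^-)<\delta$ and
$$f^-(y^{-1}Zy)\le f_\infty(Z)\le f^+(y^{-1}Zy)\qquad(y\in\mathcal U).$$
Take $\phi\ge0$ with integral one, supported in the image of $g\,\mathcal UK'$. The sum in the statement, divided by $t^{d/2}$, lies between the values of $\mu_s(\phi)$ for $f^-\otimes f_{\rm fin}$ and $f^+\otimes f_{\rm fin}$. Apply Proposition 5.3 and Theorem 4.3. ∎

**Remark 5.5.** Let $f_{\rm fin}$ be the characteristic function of the closure of a lattice $L$. If $\Xi_D\ne\emptyset$ for some $D=(P,\mathfrak o')$ of rank $b$, then $\lambda\ne0$.

Indeed, take $X\in\Xi\cap(\mathfrak o'+\mathfrak n_P)$. Its multiples $n^2X$ are rationally conjugate to it, so we may assume $X\in L$. If $f_\infty(X)>0$, then $f_P(X_P)>0$, and hence $I_D(\Xi,f)>0$.

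*Proof of Theorem 1.1.* Take $\Xi$ complete and $b=b(\mathfrak o)$. The first assertion follows by linearity from Corollary 4.4 and Theorem 5.4.

The real orbits are cones, and their invariant measures are homogeneous. So spheres have measure zero, and balls centred at $0$ have positive measure. The second assertion follows from Theorem 5.4 and Remark 5.5. ∎

**Example.** For $\mathrm{SL}_2$ we have $v(D)=1/2$ and $\operatorname{vol}[G]/\operatorname{vol}[M_0]=\pi/6$. With the Frobenius norm, the theorem gives $\frac6\pi t\log t$ nilpotent integer matrices. This agrees with the direct count of the multiples of $\left(\begin{smallmatrix}-xy&x^2\\-y^2&xy\end{smallmatrix}\right)$, with $(x,y)$ primitive and taken up to sign.

## 6. The Batyrev–Manin conjecture

In this section $\mathbf G$ is split, simply connected and almost simple over a number field $E$. All its nilpotent orbits have $E$-points, as do those of its Levi subgroups. Let $\mathfrak o$ have dimension $d\ge4$, and put $\beta=\beta(\mathfrak o)$.

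We apply the preceding sections to $G=\operatorname{Res}_{E/\mathbb Q}\mathbf G$. Restriction of scalars preserves induction data and their ranks, and multiplies $d$ by $[E:\mathbb Q]$.

### 6.1. The predicted exponents

Suppose that a polarized variety is birationally dominated by a projective $\mathbb Q$-factorial terminal variety $\mathcal Y$ with $-K_{\mathcal Y}=a\xi$, where $\xi$ is the pull-back of the polarization. The conjecture of [BM90], in the form of [Pe03] and [LST22], predicts that outside a thin set there are asymptotically $cB^a(\log B)^{\operatorname{rk}\operatorname{Pic}\mathcal Y-1}$ points of height at most $B$.

Choose a birational datum $(P,\mathfrak o')$ of rank $\beta$. By (2.2), the degrees of the coverings (1.1) multiply under induction in stages. So $\mathfrak o'$ is not birationally induced from a proper Levi subgroup of $M_P$.

In this situation, the normalization $\mathcal X$ of $\mathbf G\times^P(\overline{\mathfrak o'}+\mathfrak n_P)$ is a $\mathbb Q$-factorial terminalization of the normalization of $\overline{\mathfrak o}$. This is due to Namikawa [Na09] and Fu [Fu10]; see [Lo22, §4.3] for a uniform proof.

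The scalars contract $\mathcal X$ onto $\mathbf G/P$, so $\operatorname{Pic}\mathcal X$ has rank $\beta$. They act freely outside $\mathbf G/P$, which has codimension at least $d/2\ge2$. The quotient $\mathcal Y$ of this open set is therefore $\mathbb Q$-factorial and terminal, of Picard rank $\beta+1$. All these classes are defined over $E$ up to finite index.

The symplectic form has weight one under the scalars, so its top power has weight $d/2$. Hence $-K_{\mathcal Y}=\frac d2\xi$. The prediction is thus $cB^{d/2}(\log B)^\beta$.

### 6.2. The exceptional set

Let $\pi_1,\dots,\pi_q$ be the coverings (1.1) attached to the non-birational data. They are étale and geometrically connected, of degree at least two. They are equivariant under $\mathbf G$ and the scalars.

Let $\Xi$ be the set of $X\in\mathfrak o(E)$ such that, for each $i$, some element of $\operatorname{Gal}(\overline E/E)$ acts on $\pi_i^{-1}(X)$ without a fixed point. It is stable under $\mathbf G(E)\times E^\times$. Let $Z$ be the complement of its image in $\mathbb P\mathfrak o(E)$.

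**Lemma 6.1.** *The set $Z$ is thin. The set $\Xi_D$ is non-empty if and only if $D$ is birational.*

*Proof.* The $\pi_i$ descend to geometrically connected coverings of $\mathbb P\mathfrak o$. Outside a thin set, the Galois group acts on each fibre through the whole monodromy group [Se92, §3.3]. A transitive group on at least two points contains an element without a fixed point, by Jordan's theorem. So $Z$ is thin.

Let $D=(P,\mathfrak o')$ and $\mathcal O=\mathfrak o\cap(\mathfrak o'+\mathfrak n_P)$. The covering attached to $D$ has a section over $\mathcal O$. So $\Xi\cap\mathcal O=\emptyset$ if $D$ is not birational.

If $D$ is birational, then $\mathbf G_X\subset P$ for $X\in\mathcal O$. Hence $P$ acts transitively on $\pi_i^{-1}(\mathcal O)$, which is therefore geometrically connected. The variety $\mathcal O$ is rational over $E$, because the Jacobson–Morozov resolution of $\overline{\mathfrak o'}$ is a vector bundle over a split flag variety. Hilbert's irreducibility theorem now gives a point of $\Xi\cap\mathcal O$. ∎

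In particular, $\beta$ is admissible for $\Xi$ and every test function.

**Proposition 6.2.** *For this set $\Xi$ and $b=\beta$, the limit in Theorem 5.4 exists and equality holds.*

*Proof.* Only the lower bound remains to be proved. We approximate $\Xi$ from within by local conditions.

For a finite set $S$ of finite places, let $\mathcal W_S\subset\mathfrak o(E_S)$ be defined by the following condition on $X$: for each $i$ there is $v\in S$ such that some element of $\operatorname{Gal}(\overline{E_v}/E_v)$ has no fixed point on $\pi_i^{-1}(X_v)$. This set is open and $\mathbf G(E_S)$-stable, and its $E$-points lie in $\Xi$.

Let $\chi$ be the characteristic function of a compact open subset of $\mathfrak g(E_S)$ whose intersection with $\mathfrak o(E_S)$ lies in $\mathcal W_S$. Then
$$\sum_{X\in\Xi}f_t(g^{-1}Xg)\ge\Theta_{\mathfrak o}((\chi f)_t,g).$$
If $(P,\mathfrak o')$ is not birational, then $\mathcal W_S$ does not meet $\mathfrak o'+\mathfrak n_P$. So $(\chi f)_P$ vanishes on the conjugates of $\mathfrak o'(E)$. Thus $\beta$ is admissible for $(\mathfrak o(E),\chi f)$.

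By Theorem 5.4 in the complete case, the lower limit we seek is at least
$$\frac{c_\beta(\mathfrak o(E),\chi f)}{\operatorname{vol}[G]}\ge\frac{c_\beta(\Xi,\chi f)}{\operatorname{vol}[G]}.$$

Every compact subset of $\mathcal W_S$ lies in the support of such a $\chi$. By monotone convergence, it remains to prove the following claim: for $D=(P,\mathfrak o')$ and $Y\in\Xi_D$, almost every adelic point of $Y+\mathfrak n_P$ lies in some $\mathcal W_S$.

Fix $i$, and let $\mathcal M$ be the arithmetic monodromy group of $\pi_i$ over $\mathcal V=\mathfrak o\cap(Y+\mathfrak n_P)$. Since $\mathcal V$ contains a point of $\Xi$, the group $\mathcal M$ contains an element $\gamma$ without a fixed point.

We use the Chebotarev theorem, first for the field of constants and then over finite fields [Se12, chapter 9]. It gives infinitely many $v$ for which a proportion at least $1/(2|\mathcal M|)$ of the points of $Y+\mathfrak n_P$ over the residue field lie in $\mathcal V$ and have Frobenius conjugate to $\gamma$. All their lifts to $\mathcal O_v$ satisfy the condition for $i$ at $v$.

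These events are independent for the product measure. So almost every point satisfies one of them, and the claim follows. ∎

### 6.3. End of the proof of Theorem 1.2

Let $L$ be the $\mathcal O_E$-lattice defining the height. Let $\|\cdot\|_v$ be the archimedean norms, squared at the complex places. For a fractional ideal $\mathfrak a$, put
$$N_{\mathfrak a}(B)=\#\Big\{X\in(\Xi\cap\mathfrak aL)/\mathcal O_E^\times:\prod_{v\mid\infty}\|X\|_v\le B\,\mathrm N\mathfrak a\Big\}.$$
This depends only on the class of $\mathfrak a$.

Choose the usual fundamental domain for the units modulo torsion, defined by linear inequalities in the numbers $\log\|X\|_v$. Up to the number of roots of unity, $N_{\mathfrak a}(B)$ counts the points of $\Xi\cap\mathfrak aL$ in the dilate of a fixed bounded set $\mathcal B$ by $t=(B\,\mathrm N\mathfrak a)^{1/[E:\mathbb Q]}$.

Each real orbit is a product of cones, one for each archimedean place, and its invariant measure is a product of homogeneous measures. So $\mathcal B$ has positive measure and negligible boundary on each real orbit. Proposition 6.2, Lemma 6.1 and Remark 5.5 give
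$$N_{\mathfrak a}(B)\sim c_{\mathfrak a}B^{d/2}(\log B)^\beta,\qquad c_{\mathfrak a}>0.$$

By Möbius inversion, the number of points of $\mathbb P\mathfrak o(E)\setminus Z$ of height at most $B$ is
$$\sum_{[\mathfrak a]}\ \sum_{\mathfrak c\subset\mathcal O_E}\mu(\mathfrak c)\,N_{\mathfrak a\mathfrak c}(B/\mathrm N\mathfrak c).$$
Since $d/2\ge2$, dominated convergence applies. The count is asymptotic to
$$\zeta_E(d/2)^{-1}\Big(\sum_{[\mathfrak a]}c_{\mathfrak a}\Big)B^{d/2}(\log B)^\beta .$$
By §6.1, these are the predicted exponents.

The same argument with $\Xi$ complete gives the asymptotic on all of $\mathbb P\mathfrak o(E)$, with exponent $b(\mathfrak o)$. The cone over a proper closed subset has measure zero on each real orbit. By Theorem 5.4, removing such a subset does not change the leading term. ∎
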